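# Carleson's theorem for orthogonal polynomials on the real line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p_n$ be the orthonormal polynomials of an arbitrary measure on the real line. We prove that every series $\sum c_np_n$ with $c\in\ell^2$ converges almost everywhere with respect to the absolutely continuous part of the measure. In particular, the analogue of Luzin's conjecture holds for every weight. We also construct a singular continuous measure for which such a series diverges at every point of the support.

## 1. Introduction

Let $\mu$ be a probability measure on $\mathbb R$ with infinite support and finite moments. Let $w$ be the density of its absolutely continuous part, and let $p_0,p_1,\dots$ be its orthonormal polynomials, with positive leading coefficients. Luzin's problem for orthogonal polynomials asks whether $\sum c_np_n$ converges $\mu$-almost everywhere whenever $\sum|c_n|^2<\infty$. See [1, 13] for background.

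### Previous results

- For every $\mu$, the Rademacher–Menshov theorem gives convergence if $\sum|c_n|^2\log^2(n+2)<\infty$; see [1].
- For the Chebyshev weight, the positive answer is Carleson's theorem [5]. It was extended to Hermite and Laguerre series by Muckenhoupt [11].
- Badkov [2] extended it to generalized Jacobi weights $H(x)(1-x)^\alpha(1+x)^\beta\prod|x-x_\nu|^{\gamma_\nu}$, with $H$ positive and Dini continuous.
- On the unit circle the answer is negative. Denisov [6] recently constructed an everywhere divergent $\ell^2$ series for a positive continuous weight.

The extensions of Carleson's theorem rely on pointwise asymptotics or bounds for $p_n$, which are not available in general. To my knowledge, the problem on the line was open even for positive continuous weights on $[-1,1]$.

### New results

**Theorem 1.** *For every $\mu$ and every $c\in\ell^2$, the series $\sum c_np_n(x)$ converges for Lebesgue-almost every $x$ with $w(x)>0$.*

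No Szegő condition, regularity or compactness of the support is assumed. At an atom $x$, Bessel's inequality gives $\sum p_n(x)^2\le1/\mu(\{x\})$, so the series converges there too. This gives the following.

**Corollary.** *If $\mu$ has no singular continuous part, the orthogonal polynomial expansion of every $f\in L^2(\mu)$ converges $\mu$-almost everywhere. Its sum is the projection of $f$ onto the closure of the polynomials, and so equals $f$ when the polynomials are dense.*

The hypothesis of the corollary cannot be dropped.

**Theorem 2.** *There are a compactly supported singular continuous measure $\mu$ and a sequence $c\in\ell^2$ such that the partial sums of $\sum c_np_n(x)$ are unbounded at every $x\in\operatorname{supp}\mu$.*

### Method

Our approach shares a viewpoint with that used by Musil and Spektor [12] for Hermite series. Locally, a partial sum is a Hilbert transform placed between two multipliers, and the errors of this approximation are operators of the same kind. They obtain the multipliers from asymptotics of Hermite functions. We obtain them, at each location and scale, from Weyl functions, and the errors are then given by an exact identity (Lemma 3).

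Our comparison of Weyl functions in the hyperbolic metric is inspired by Breimesser–Pearson [4] and Remling [15]. The organization into levels and trees follows Fefferman [7] and Lacey–Thiele [10], with a family of metrics on the set of frequencies as in [3]. Orthogonality between trees comes from the fact that truncating a resolvent vector produces another resolvent vector.

We use basic facts on Jacobi matrices [16] and Hardy spaces [8]. Among them is the Carleson embedding theorem: if a measure $\nu$ on the upper half-plane $\mathbb C_+$ satisfies $\nu(L\times(0,|L|])\le\|\nu\|_*|L|$ for all intervals $L$, then
$$\int|F|^2d\nu\le C\|\nu\|_*\|F\|_{H^2}^2 .$$
Carleson's convergence theorem is not used.

### Notation

The standard basis of $\ell^2(\mathbb N_0)$ is $(\mathbf e_n)$. We write $u\cdot v=\sum u_lv_l$, without conjugation. The projection onto the coordinates $l\ge n$ is $Q_n$, and $P_z$ is the Poisson kernel of $\mathbb C_+$.

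Let $\beta$ be the hyperbolic distance on $\mathbb C_+$, with length element $|dz|/\operatorname{Im}z$. Real Möbius maps of positive determinant preserve it, holomorphic self-maps do not increase it (Schwarz–Pick), and
$$\Big|\log\frac{\operatorname{Im}u}{\operatorname{Im}v}\Big|\le\beta(u,v),\qquad |u-\bar v|=2\sqrt{\operatorname{Im}u\operatorname{Im}v}\,\cosh\frac{\beta(u,v)}2. \tag{1}$$

## 2. Resolvent vectors

Write $xp_n=a_{n+1}p_{n+1}+b_np_n+a_np_{n-1}$ with $a_0=0$, and let $J$ be the corresponding Jacobi matrix. If $J$ is not essentially self-adjoint, then $\sum p_n(x)^2<\infty$ for every $x$ [16], and Theorem 1 is trivial. We therefore assume that $J$ is self-adjoint. So is its restriction $J_n$ to the coordinates $l\ge n$.

For $z=x+iy\in\mathbb C_+$ put
$$u_n(z)=(J_n-z)^{-1}\mathbf e_n,\qquad m_n(z)=u_n(z)\cdot\mathbf e_n=\int\frac{d\mu_n(t)}{t-z},\qquad k_n(z)=\frac{u_n(z)}{\sqrt{\operatorname{Im}m_n(z)}}.$$
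Here $\mu_n$ is the spectral measure of $J_n$, and $\mu_0=\mu$. Applying $J_{l-1}-z$ to $\mathbf e_{l-1}-a_lu_l$ gives
$$u_{l-1}=m_{l-1}(\mathbf e_{l-1}-a_lu_l),\qquad m_l=a_l^{-2}\big(b_{l-1}-z-1/m_{l-1}\big). \tag{2}$$

Define a metric on $\mathbb N_0$ by
$$d_z(n,n')=\sum_{n<l\le n'}\log(1+\rho_l(z))\quad(n\le n'),\qquad \rho_l(z)=\frac{y}{a_l^2\operatorname{Im}m_l(z)}.$$
We have $1/\rho_l=a_l^2\int|t-z|^{-2}d\mu_l(t)$, and $\log(1+C\rho)\le C\log(1+\rho)$ for $C\ge1$. Hence each term of $d_{x+iy}$ increases with $y$, and, term by term,
$$d_{x+2iy}\le4d_{x+iy},\qquad d_{x'+iy}\le3d_{x+iy}\quad\text{if }|x-x'|\le y. \tag{3}$$

Put $\tau_l=-a_lm_{l-1}(\operatorname{Im}m_l/\operatorname{Im}m_{l-1})^{1/2}$. By (2), $Q_lk_{l-1}=\tau_lk_l$ and $|\tau_l|^2=(1+\rho_l)^{-1}$. Thus for $l\le l'$,
$$Q_{l'}k_l(z)=\tau\,k_{l'}(z)\quad\text{with}\quad|\tau|=e^{-d_z(l,l')/2}. \tag{4}$$
The resolvent identity gives
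$$u_n(z)\cdot\overline{u_n(z')}=\frac{m_n(z)-\overline{m_n(z')}}{z-\bar z'},$$
and the same formula without the conjugations. By Schwarz–Pick, the unconjugated expression is no larger in modulus. With (1) and (4) we get, for $l\le l'$,
$$|k_l(z)\cdot k_{l'}(z')|,\ \ |k_l(z)\cdot\overline{k_{l'}(z')}|\ \le\ \frac{2\,e^{-d_z(l,l')/2}\,e^{\beta(m_{l'}(z),m_{l'}(z'))/2}}{|z-\bar z'|}. \tag{5}$$

Now define a scalar and two real vectors:
$$\lambda_n(z)=\frac{p_n(x)+a_np_{n-1}(x)m_n(z)}{\sqrt{\operatorname{Im}m_n(z)}},\qquad\psi_n(z)=\operatorname{Im}\big(\overline{\lambda_n(z)}\,k_n(z)\big),$$
$$\Phi_n(z)=\sum_{l<n}p_l(x)\mathbf e_l+\psi_n(z).$$
To see their meaning, let $f=\sum c_lp_l$ and $e(t)=(p_n(t)+a_np_{n-1}(t)m_n(z))/\sqrt{\operatorname{Im}m_n(z)}$. For real $c$,
$$c\cdot\psi_n(z)=\operatorname{Im}\Big(\overline{e(x)}\int\frac{e(t)f(t)}{t-z}\,d\mu(t)\Big).$$
This is a Stieltjes transform between two multipliers.

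Let $\Sigma$ be the set of $x$ for which $m_0(x)=\lim_{y\downarrow0}m_0(x+iy)$ exists in $\mathbb C_+$. It equals $\{w>0\}$ up to a null set. By (2), all the limits $m_n(x)\in\mathbb C_+$ exist for $x\in\Sigma$.

**Lemma 3.** *The $n$-th coordinate of $\psi_n(z)$ is $p_n(x)$, and*
$$(J-x)\Phi_n=y\operatorname{Re}(\bar\lambda_nk_n),\qquad\Phi_l-\Phi_{l-1}=\frac{\rho_l}{1+\rho_l}\operatorname{Re}\lambda_l\,\operatorname{Im}k_l. \tag{6}$$
*If $x\in\Sigma$, then $|\lambda_n(x)|^2=1/\operatorname{Im}m_0(x)$, and for finitely supported $c$,*
$$\lim_{y\downarrow0}c\cdot\psi_n(x+iy)=\sum_{l\ge n}c_lp_l(x). \tag{7}$$

*Proof.* The first claim follows from the definition. Since $(J_n-x)u_n=\mathbf e_n+iyu_n$,
$$(J-x)\psi_n=a_np_n\mathbf e_{n-1}-a_np_{n-1}\mathbf e_n+y\operatorname{Re}(\bar\lambda_nk_n).$$
The first two terms cancel $(J-x)\sum_{l<n}p_l\mathbf e_l$. This proves the first identity in (6).

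The three-term recurrence and (2) give
$$p_{l-1}+a_{l-1}p_{l-2}m_{l-1}=-m_{l-1}\big(a_lp_l+a_l^2p_{l-1}m_l+iyp_{l-1}\big),$$
that is, $\lambda_{l-1}=\tau_l(\lambda_l+i\rho_l\operatorname{Im}\lambda_l)$. Therefore
$$\Phi_l-\Phi_{l-1}=\psi_l-Q_l\psi_{l-1}=\operatorname{Im}\Big[\Big(\bar\lambda_l-\frac{\bar\lambda_l-i\rho_l\operatorname{Im}\lambda_l}{1+\rho_l}\Big)k_l\Big],$$
which is the second identity.

Let $x\in\Sigma$ and $y\downarrow0$. Then $\rho_l\to0$, while $\lambda_l$ and each coordinate of $k_l$ have finite limits. Hence $|\lambda_l(x)|=|\lambda_{l-1}(x)|$, and $\Phi_N-\Phi_n\to0$ coordinatewise. Taking $N$ beyond the support of $c$ gives (7). ∎

**Lemma 4.** *For all $n$, $\omega\in\mathbb C_+$ and $v\in\ell^2$,*
$$\int|v\cdot k_n(z)|^2e^{-\beta(m_n(z),\omega)}d\nu(z)\le C\|\nu\|_*\|v\|^2,$$
*where $C$ is an absolute constant.*

*Proof.* Put $b=(m_n-\omega)/(m_n-\bar\omega)$ and $U=\sqrt{2\operatorname{Im}\omega}\;u_n/(m_n-\bar\omega)$. The resolvent identity gives the de Branges–Rovnyak kernel
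$$U(z)\cdot\overline{U(z')}=\frac{i\,(1-b(z)\overline{b(z')})}{z-\bar z'}.$$
The kernel $i/(z-\bar z')$ is $2\pi$ times the reproducing kernel of $H^2$, and it exceeds the kernel above by a positive definite kernel. Thus $z\mapsto v\cdot U(z)$ lies in $H^2$, with norm at most $\sqrt{2\pi}\|v\|$. By (1), $|v\cdot U|^2\ge\frac12e^{-\beta(m_n,\omega)}|v\cdot k_n|^2$. Apply the embedding theorem. ∎

## 3. The Weyl functions vary slowly, uniformly in $n$

Put $\eta=1/8$. Let $0<\varepsilon\le\eta/2$ be an absolute constant, to be fixed in Lemma 6. For $x\in\Sigma$ define
$$\kappa(x,y)=\int\min\{2,\beta(m_0(t),m_0(x))\}^2P_{x+iy}(t)\,dt,$$
where the minimum is read as $2$ if $t\notin\Sigma$. Almost every $x\in\Sigma$ is a density point of $\Sigma$ and a point of approximate continuity of $m_0$. At such a point, $\kappa(x,y)\to0$ as $y\downarrow0$.

Up to a null set, $\Sigma$ is therefore a countable union of measurable sets $G$ of positive measure, each contained in an interval $I_0$, such that
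$$\inf_G\operatorname{Im}m_0>0,\qquad\kappa(x,y)\le\varepsilon^2\quad(x\in G,\ 0<y\le|I_0|).$$
It suffices to prove convergence almost everywhere on one such $G$. After an affine change of variable, $I_0=[0,1)$. From now on, constants in $\lesssim$ depend only on $\inf_G\operatorname{Im}m_0$.

**Lemma 5.** *Let $x,x'\in G$, $0<t\le y\le1$, $z=x+iy$ and $R=1+|x-x'|/y$. For every $n$ the following hold.*

(a) *The function $F_{n,z}(\zeta)=\dfrac{m_n(\zeta)-m_n(z)}{m_n(\zeta)-\overline{m_n(z)}}$ satisfies $\int_{\mathbb R}|F_{n,z}|^2P_z\le\varepsilon^2$.*

(b) *$\beta(m_n(x+it),m_n(z))\le\varepsilon\log(y/t)$ and $\beta(m_n(z),m_n(x'+iy))\le1+\eta\log R$.*

(c) *$d_{x+it}\le2(t/y)^{1/2}d_{x+iy}$ and $d_{x+iy}\le3R^\eta d_{x'+iy}$.*

*Proof.* (a) Define
$$\tilde m_0\equiv m_0(x),\qquad\tilde m_l(\zeta)=a_l^{-2}\big(b_{l-1}-\bar\zeta-1/\tilde m_{l-1}(\zeta)\big).$$
These functions are antiholomorphic in $\mathbb C_+$, continuous up to $\mathbb R$, and take values in $\mathbb C_+$. At a real point $s\in\Sigma$, this recursion and (2) apply the same hyperbolic isometries. So
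$$\beta(m_n(s),\tilde m_n(s))=\beta(m_0(s),m_0(x)).$$

Let $F=F_{n,z}$, and define $\tilde F$ by replacing $m_n(\zeta)$ with $\tilde m_n(\zeta)$ in the formula for $F$. Both take values in the unit disc, where Euclidean distance is at most hyperbolic distance. Hence $\int|F-\tilde F|^2P_z\le\kappa(x,y)$. The product $F\overline{\tilde F}$ is bounded, holomorphic, and zero at $z$, so $\int F\overline{\tilde F}P_z=0$. It follows that
$$\int|F|^2P_z\le\int|F-\tilde F|^2P_z\le\varepsilon^2.$$

(b) Transfer $F$ to the disc, sending $z$ to $0$, and bound its first Taylor coefficient by its $H^2$ norm. This gives
$$y|m_n'(z)|\le\varepsilon\operatorname{Im}m_n(z). \tag{8}$$
Integration along the vertical line gives the first inequality. For the second, move up to height $\max(y,|x-x'|)\le1$, then across, then down. The horizontal move contributes at most $1$ by Schwarz–Pick.

(c) Differentiating (2) gives $1=(-1/m_{l-1})'-a_l^2m_l'$. Inequality (8) also holds for $-1/m_{l-1}$, whose imaginary part is $y(1+1/\rho_l)$. Thus $1\le\varepsilon(1+2/\rho_l(z))$, so $\rho_l(z)\le1$. By (b) and (1),
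$$\rho_l(x+it)\le(t/y)^{1-\varepsilon}\rho_l(z),\qquad\rho_l(z)\le3R^\eta\rho_l(x'+iy).$$
Both claims follow, using $\rho/2\le\log(1+\rho)\le\rho$ on $[0,1]$ for the first. ∎

The multipliers $\lambda_n$ will be controlled by
$$\Theta_n(x,y)=\exp\operatorname{diam}_\beta\{m_n(x+it):0\le t\le y\},$$
which increases with $y$.

**Lemma 6.** *Let $x\in G$ and $0<t\le y\le1$. For all $l$ and $n$ the following hold.*

(a) *$|\lambda_n(x+it)|^2\lesssim\Theta_n(x,y)$.*

(b) *$\Theta_l(x,y)\lesssim(1+d_{x+iy}(l,n))^\eta\,\Theta_n(x,y)$.*

(c) *For every dyadic $I\subset[0,1)$ and $A\ge1$,*
$$|\{x\in G\cap I:\Theta_n(x,|I|)>A\}|\lesssim A^{-16}|I|.$$

*Proof.* (a) The number $|\lambda_n(x+it)|^{-2}$ is the imaginary part of the image of $m_n(x+it)$ under a real Möbius map that does not depend on $t$. Compare with $t=0$, using (1) and Lemma 3.

(b) The isometry $u\mapsto a_l^{-2}(b_{l-1}-x-1/u)$ sends $m_{l-1}(x+is)$ to $m_l(x+is)+is/a_l^2$. That point is at distance $\log(1+\rho_l(x+is))$ from $m_l(x+is)$. Summing over the indices gives
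$$|\log\Theta_l(x,t)-\log\Theta_n(x,t)|\le2d_{x+it}(l,n).$$
Take $t=y(1+d_{x+iy}(l,n))^{-2}$. By Lemma 5(c) the right side is at most $4$. By Lemma 5(b), $\Theta_l(x,y)\le(y/t)^\varepsilon\Theta_l(x,t)$. This proves (b).

(c) We use a John–Nirenberg stopping argument [9]. For each dyadic $K$ meeting $G$, fix $x_K\in K\cap G$ and put $z_K=x_K+i|K|$. We may assume that $I$ meets $G$. Its stopping intervals are the maximal dyadic $K\subset I$ that meet $G$ and satisfy $\beta(m_n(z_K),m_n(z_I))>1$.

For these intervals, $|F_{n,z_I}(z_K)|>\tanh\frac12$ and $|z_K-\bar z_I|\le3|I|$. By Lemma 5(a), the function $F_{n,z_I}(\zeta)/(\zeta-\bar z_I)$ has squared $H^2$ norm at most $\pi\varepsilon^2/|I|$. The measure with mass $|K|$ at each stopping point $z_K$ has $\|\cdot\|_*\le3$. The embedding theorem therefore gives
$$\sum|K|\le C_0\varepsilon^2|I|,$$
with $C_0$ absolute. Fix $\varepsilon$ so that $C_0\varepsilon^2\le e^{-96}$, and repeat the construction inside each stopping interval. The $r$-th generation has total length at most $e^{-96r}|I|$.

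Passing from $K$ to its dyadic parent moves $z_K$, and hence $m_n(z_K)$, by hyperbolic distance at most $2$. Each generation thus moves $m_n(z_K)$ by at most $3$. If $x\in G\cap I$ lies in no interval of generation $r$, then $\beta(m_n(z_K),m_n(z_I))\le3r-2$ for all dyadic $K\subset I$ containing $x$. Every point $x+it$ with $0<t\le|I|$ is within distance $2$ of such a $z_K$. So $\Theta_n(x,|I|)\le e^{6r}$, and (c) follows. ∎

## 4. Levels and trees

Fix a measurable function $n:G\to\mathbb N_0$ with finitely many values, an integer $S\ge0$, and a number $\Lambda\ge1$. The *scales* are $1,2^{-1},\dots,2^{-S}$. For a scale $y$, let $I(x,y)$ be the dyadic interval of length $y$ containing $x$.

For dyadic $I\subset[0,1)$ with $|I|\ge2^{-S}$, define
$$d_I(l,l')=\sum_{l<r\le l'}\ \sup_{x\in I}\log\big(1+\rho_r(x+i|I|)\big)\qquad(l\le l').$$
These metrics increase with $I$. Each makes $\mathbb N_0$ isometric to a subset of the line. By (3), $d_{x+i|I|}\le d_I\le3d_{x+i|I|}$ for $x\in I$. Put
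$$E(I,\xi)=\{x\in G\cap I:d_I(n(x),\xi)\le1\},$$
$$M(I,l)=\sup_{I\subset I'\subset[0,1)}\ \sup_{\xi\in\mathbb N_0}\frac{|E(I',\xi)|}{|I'|\,(1+d_I(l,\xi))},$$
where $I'$ is dyadic. Then $0<M\le1$, and $M$ increases as $I$ shrinks.

A scale $y$ has *level* $j\ge0$ at $x$ if
$$2^{-j-1}<M(I(x,y),n(x))\le2^{-j}.$$
The scales of a given level at $x$ are consecutive. When $j$ is fixed, we write
$$\delta=2^{-j},\qquad W=W_j=\Lambda2^{\eta j}.$$

**Lemma 7.** *Let $Y\subset G$ be measurable, and let $y(x)$ be a measurable choice of a scale of level $j$ at each $x\in Y$. For every interval $L$, every $\xi$ and every $B\ge1$,*
$$\int_{\{x\in Y\cap L:\ y(x)\le|L|\}}\exp\big(-d_{x+iy(x)}(n(x),\xi)/B\big)\,dx\lesssim B^2\delta|L|.$$

*Proof.* Let $Y_B$ be the part of the domain of integration where $d_{x+iy(x)}(n(x),\xi)\le B$. It suffices to show $|Y_B|\lesssim B^2\delta|L|$ for all $B\ge1$, and then to sum over the multiples of $B$.

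Write $I(x)=I(x,y(x))$. Consider the maximal dyadic intervals $K'$ that meet $Y_B$ and contain no $I(x)$ with $x\in Y_B$. They are disjoint, cover $Y_B$, and lie in $3L$.

Let $K$ be the parent of such a $K'$. By maximality, $K\supset I(x_0)$ for some $x_0\in Y_B$. For $x\in Y_B\cap K'$ we have $K\subset I(x)$, so $d_K(n(x),\xi)\le3B$. Cover the $d_K$-ball of radius $3B$ about $\xi$ by $O(B)$ unit balls whose centres $\xi'$ lie in that ball. Each centre satisfies $d_{I(x_0)}(n(x_0),\xi')\le6B$. Since $M(I(x_0),n(x_0))\le\delta$, we obtain
$$|E(K,\xi')|\le(1+6B)\delta|K|.$$
Thus $|Y_B\cap K'|\lesssim B^2\delta|K'|$. Sum over $K'$. ∎

**Trees.** Call $(I,\xi)$ *heavy* at level $j$ if $|E(I,\xi)|>2^{-j-1}|I|$. Choose greedily, taking longer intervals first, a maximal family $\mathcal T_j$ of heavy pairs $T=(I_T,\xi_T)$ whose sets $E(I_T,\xi_T)$ are disjoint. This family is finite, and
$$\sum_{T\in\mathcal T_j}|I_T|\le2^{j+1}. \tag{9}$$

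Suppose that level $j$ occurs at $x$, and let $I=I(x,y)$ for the largest scale $y$ of that level. There is a heavy pair $(I',\xi)$ with $I'\supset I$ and $d_I(n(x),\xi)\le2^{j+1}$. The set $E(I',\xi)$ meets $E(I_T,\xi_T)$ for some $T\in\mathcal T_j$ with $I_T\supset I'$, and then $d_{I'}(\xi,\xi_T)\le2$. Choose one such $T=T_j(x)$, depending only on $(I,n(x))$. For every scale $y$ of level $j$ at $x$, we have
$$x\in I_T,\qquad y\le|I_T|,\qquad d_{x+iy}(n(x),\xi_T)\le2^{j+2}. \tag{10}$$

Call the $2j+6$ largest scales of level $j$ at $x$ *outer* (all of them, if there are fewer). Call the others *inner*. By (10) and Lemma 5(c),
$$d_{x+iy}(n(x),\xi_T)\le1\quad\text{for every inner scale }y. \tag{11}$$

**An exceptional set.** Let $X$ be the set of $x\in G$ such that
$$\Theta_{\xi_T}(x,|I_T|)\le W_j\Big(1+\frac{\operatorname{dist}(x,I_T)}{|I_T|}\Big)^\eta\quad\text{for all }j\text{ and all }T\in\mathcal T_j. \tag{12}$$
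Apply Lemma 6(c) to each dyadic interval of length $|I_T|$. Since $16\eta=2$, (9) gives
$$|G\setminus X|\lesssim\sum_jW_j^{-16}\sum_{T\in\mathcal T_j}|I_T|\lesssim\Lambda^{-16}. \tag{13}$$

Let $x,x'\in X$, let $y$ have level $j$ at $x'$, and put $R=1+|x-x'|/y$. Then, for every $l$,
$$\Theta_l(x,y)\lesssim W^2R^{2\eta}\big(1+d_{x'+iy}(l,n(x'))\big)^\eta. \tag{14}$$
To see this, take $T=T_j(x')$. By (10) and (12), $\Theta_{\xi_T}(x,y)\le WR^\eta$. By (10) and Lemma 5(c),
$$d_{x+iy}(l,\xi_T)\lesssim R\,2^j\big(1+d_{x'+iy}(l,n(x'))\big).$$
Lemma 6(b) and $2^{\eta j}\le W$ now give (14).

Taking $x=x'$ and using Lemma 6(a), we get, for a scale $y$ of level $j$ at $x\in X$,
$$|\lambda_l(x+it)|\lesssim W\quad\text{whenever }t\le y\text{ and }d_{x+iy}(l,n(x))\le1. \tag{15}$$

## 5. Two orthogonality estimates

Fix a level $j$. Vector integrals below are Bochner integrals. In our applications the integrands are bounded in the graph norm of $J$, since only finitely many indices and scales occur.

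### Terms at a single scale

Let $\mathcal A(x,y)$ be the set of finite linear combinations, with coefficients of total modulus at most $1$, of the vectors
$$k_l(x+it),\ \ \overline{k_l(x+it)},\qquad t\in\{y/2,y\},\quad d_{x+iy}(l,n(x))\le1.$$

**Lemma 8.** *Let $Y\subset X$ be measurable, and let $y(x)$ be a measurable choice of a scale of level $j$ at each $x\in Y$. Let $h_x\in\mathcal A(x,y(x))$ be a measurable family of real vectors. Suppose that $(J-x)h_x\in y(x)\mathcal A(x,y(x))$ whenever $y(x)<1$. Then*
$$\Big\|\int_Yh_x\,dx\Big\|^2\lesssim W\delta.$$

*Proof.* Take $x,x'\in Y$ with $y=y(x)\le y'=y(x')$. Put
$$R=1+|x-x'|/y',\qquad D=d_{x+iy}(n(x),n(x')).$$
We claim that, with an absolute constant $c_0>0$,
$$|v\cdot v'|\lesssim\frac{WR^{2\eta-1}}{y'}\exp(-c_0R^{-\eta}D)\qquad\big(v\in\mathcal A(x,y),\ v'\in\mathcal A(x',y')\big). \tag{16}$$

It suffices to consider generators, with indices $l,l'$ and points $z=x+it$, $z'=x'+it'$. We apply (5). First, $|z-\bar z'|\gtrsim Ry'$. Next, let $l^*=\max(l,l')$. Passing from $z$ through $x+iy'$ and $x'+iy'$ to $z'$, Lemma 5(b) and (14) give
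$$e^{\beta(m_{l^*}(z),m_{l^*}(z'))}\lesssim R^\eta\Theta_{l^*}(x,y')\lesssim W^2R^{3\eta}\big(1+d_{x'+iy'}(l^*,n(x'))\big)^\eta.$$

- If $l\le l'$, the last factor is at most $2$. By (3), the decaying factor in (5) is at most $\exp(-d_{x+iy}(l,l')/8)$.
- If $l>l'$, the decaying factor is at most $\exp(-d_{x'+iy'}(l,l')/8)$. Half of this exponent absorbs the last factor, which is at most $2+d_{x'+iy'}(l,l')$.

Now $d_{x+iy}\le d_{x+iy'}\le3R^\eta d_{x'+iy'}$. In both cases we therefore retain a factor $\exp(-c_0R^{-\eta}d_{x+iy}(l,l'))$. The same comparison gives $D\le1+d_{x+iy}(l,l')+3R^\eta$. This proves (16).

If $R>2$, then $y\le y'<|x-x'|<1$, and we use the identity
$$(x-x')\,h_x\cdot h_{x'}=h_x\cdot(J-x')h_{x'}-(J-x)h_x\cdot h_{x'}.$$
Applying (16) to its right side gains a factor $y'/|x-x'|\lesssim1/R$. So for all $R$,
$$|h_x\cdot h_{x'}|\lesssim\frac{WR^{2\eta-2}}{y'}\exp(-c_0R^{-\eta}D).$$

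Fix $x'$, and integrate over those $x$ with $y(x)\le y'$ and $2^r\le R<2^{r+1}$. Apply Lemma 7 with $\xi=n(x')$, with $|L|=2^{r+2}y'$, and with $B$ comparable to $2^{\eta r}$. The integral is $\lesssim W\delta\,2^{(4\eta-1)r}$. Sum over $r\ge0$, integrate over $x'\in Y\subset[0,1)$, and use the symmetry in $x$ and $x'$. ∎

### The trees

For $T\in\mathcal T_j$, let $Y_T$ be the set of $x\in X$ that have an inner scale of level $j$ and satisfy $T_j(x)=T$. These sets are disjoint. For $x\in Y_T$, let $y_1(x)\le y_2(x)$ be the smallest and largest inner scales of level $j$, and put
$$z_1(x)=x+iy_1(x)/2,\qquad z_2(x)=x+iy_2(x).$$
Given a measurable $g:X\to[-1,1]$, define
$$h_T=\int_{Y_T}g(x)\big(\psi_{\xi_T}(z_1(x))-\psi_{\xi_T}(z_2(x))\big)\,dx.$$

**Lemma 9.** $\ \big\|\sum_{T\in\mathcal T_j}h_T\big\|^2\lesssim W^3\delta$.

*Proof.* Fix $T$ and write $\xi=\xi_T$, $I=I_T$. Let $\zeta=x_I+i|I|$ with $x_I\in I\cap G$, and put $r(z)=|z-\bar\zeta|/|I|\ge1$.

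Let $\nu$ be the sum over $s=1,2$ of the images, under $x\mapsto z_s(x)$, of the measures
$$\exp\big(-d_{z_s(x)}(n(x),\xi)/2\big)\,dx\quad\text{on }\bigcup_{T'\in\mathcal T_j}Y_{T'}.$$
Lemma 7, together with (3), (10) and (11), gives
$$\|\nu\|_*\lesssim\delta,\qquad|Y_T|\lesssim\delta|I|. \tag{17}$$

*Step 1: an embedding.* Let $z=x+iy$ with $x\in X$ and $y\le1$. Passing through $x+i|I|$, and using (12) and Lemma 5(b), we get
$$e^{\beta(m_\xi(z),m_\xi(\zeta))}\lesssim Wr(z)^{2\eta}.$$
Lemma 4 with $\omega=m_\xi(\zeta)$ therefore gives
$$\int|v\cdot k_\xi(z)|^2\,r(z)^{-2\eta}\,d\nu(z)\lesssim W\delta\|v\|^2\qquad(v\in\ell^2). \tag{18}$$

*Step 2: the vector $\tilde h=(J-\bar\zeta)h_T$.* We have $\psi_\xi(z_1)-\psi_\xi(z_2)=\Phi_\xi(z_1)-\Phi_\xi(z_2)$. By (6) and (15), applying $J-\bar\zeta$ to this vector gives a combination of the vectors $k_\xi(z_s)$ and their conjugates, with coefficients $\lesssim W|I|$.

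For $x\in Y_T$ we have $r(z_s(x))\le3$, and the density defining $\nu$ is at least $e^{-1/2}$. Cauchy–Schwarz, (17) and (18) give
$$|v\cdot\tilde h|\lesssim W|I|\,(\delta|I|)^{1/2}(W\delta)^{1/2}\|v\|.$$
Hence $\|\tilde h\|\lesssim W^{3/2}\delta|I|^{3/2}$.

*Step 3: cancellation.* By Lemma 3, $h_T$ is supported on the coordinates $l>\xi$. Hence $Jh_T=J_\xi h_T$ and $h_T\cdot\mathbf e_\xi=0$, so
$$\tilde h\cdot k_\xi(z)=(z-\bar\zeta)\,h_T\cdot k_\xi(z).$$
Summing (17) over dyadic ranges of $r$ gives $\int r^{2\eta-2}d\nu\lesssim\delta|I|$. By Cauchy–Schwarz and (18),
$$\int|h_T\cdot k_\xi|\,d\nu\le\frac1{|I|}\Big(\int|\tilde h\cdot k_\xi|^2r^{-2\eta}d\nu\Big)^{1/2}\Big(\int r^{2\eta-2}d\nu\Big)^{1/2}\lesssim W^2\delta^2|I|. \tag{19}$$

*Step 4: the trees of lower frequency.* Let $\xi_{T'}\le\xi$ and $x\in Y_{T'}$. Since $h_T=Q_\xi h_T$, formulas (4), (11) and (15) give
$$|h_T\cdot\psi_{\xi_{T'}}(z_s(x))|\lesssim W\exp\big(-d_{z_s(x)}(n(x),\xi)/2\big)\,|h_T\cdot k_\xi(z_s(x))|.$$
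Integrate in $x$, and sum over $s$ and $T'$. By (19),
$$\sum_{T':\ \xi_{T'}\le\xi_T}|h_T\cdot h_{T'}|\lesssim W\int|h_T\cdot k_\xi|\,d\nu\lesssim W^3\delta^2|I_T|.$$
Finally, $\|\sum h_T\|^2$ is at most twice the sum of the left side over $T$. The lemma follows from (9). ∎

## 6. Proof of Theorem 1

For $x\in X$ write $n=n(x)$ and $\Psi(x)=\psi_n(x+i2^{-S-1})$. Telescoping over the scales gives
$$\Psi(x)=\psi_n(x+i)+\sum_y\big(\Phi_n(x+iy/2)-\Phi_n(x+iy)\big).$$
Group the terms by level, assigning $\psi_n(x+i)$ to the level of the scale $1$. If $x\in Y_T$ with $T\in\mathcal T_j$, the inner scales of level $j$ contribute
$$\Phi_n(z_1)-\Phi_n(z_2)=\big[\psi_{\xi_T}(z_1)-\psi_{\xi_T}(z_2)\big]+\big[\Phi_n(z_1)-\Phi_{\xi_T}(z_1)\big]-\big[\Phi_n(z_2)-\Phi_{\xi_T}(z_2)\big].$$
The first bracket is the term treated in Lemma 9.

At each $x$, at most $2j+9$ terms of level $j$ remain:

- the term $\psi_n(x+i)$, at scale $1$;
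- the terms $\Phi_n(x+iy/2)-\Phi_n(x+iy)=\psi_n(x+iy/2)-\psi_n(x+iy)$, at the outer scales $y$;
- the last two brackets, at the scales $y_1$ and $y_2$.

After multiplication by $g(x)$ and division by a constant multiple of $W$, each satisfies the hypotheses of Lemma 8. This follows from (6) and (15). For the last two brackets, sum the second identity in (6) over the indices between $n$ and $\xi_T$. By (11), the sum of the numbers $\rho_l/(1+\rho_l)$ over these indices is at most $d_{z_s}(n,\xi_T)\le1$.

Lemmas 8 and 9 now give
$$\Big\|\int_Xg(x)\Psi(x)\,dx\Big\|\lesssim\sum_{j\ge0}(j+1)W_j^{3/2}2^{-j/2}=\Lambda^{3/2}\sum_{j\ge0}(j+1)2^{-5j/16}\lesssim\Lambda^{3/2}.$$

Let $c$ be real and finitely supported, and take $g=\operatorname{sign}(c\cdot\Psi)$. Then $\int_X|c\cdot\Psi|\,dx\lesssim\Lambda^{3/2}\|c\|$. By Chebyshev's inequality and (13),
$$|\{x\in G:|c\cdot\psi_{n(x)}(x+i2^{-S-1})|>\Lambda^2\|c\|\}|\lesssim\Lambda^{-1/2}.$$
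The constant does not depend on $S$ or on $n(\cdot)$. Choose $n(x)$ to be the least index maximizing $|\sum_{l\ge n}c_lp_l(x)|$, and let $S\to\infty$. By (7) and Fatou's lemma,
$$\Big|\Big\{x\in G:\max_n\Big|\sum_{l\ge n}c_lp_l(x)\Big|>\Lambda^2\|c\|\Big\}\Big|\lesssim\Lambda^{-1/2}. \tag{20}$$

Now let $c\in\ell^2$ be real. Apply (20) to $c\,\mathbf 1_{[N,N']}$ and let $N'\to\infty$. Outside a subset of $G$ of measure $\lesssim\Lambda^{-1/2}$,
$$\sup_{N\le n\le n'}\Big|\sum_{l=n}^{n'}c_lp_l(x)\Big|\le2\Lambda^2\|Q_Nc\|.$$
The right side tends to $0$ as $N\to\infty$. So, for each $\theta>0$, the subset of $G$ on which the limiting oscillation of the partial sums exceeds $\theta$ has measure $\lesssim\Lambda^{-1/2}$. Since $\Lambda$ is arbitrary, this set is null.

Thus the series converges almost everywhere on $G$, and hence on $\Sigma$. For complex $c$, treat the real and imaginary parts separately. ∎

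## 7. Proof of Theorem 2

We first realize the Haar basis approximately as the eigenbasis of a Jacobi matrix. Cutting Haar functions at their midpoints is related to the divergent rearrangements of the Haar system found by Ul'yanov and Olevskii; see [14].

**Lemma 10.** *For every $A>0$ there are a probability measure $\sigma$ with $N\ge2$ atoms $x_i$, of masses $\sigma_i$, and a unit vector $v\in\mathbb R^N$ with the following property. If $q_0,\dots,q_{N-1}$ are the orthonormal polynomials of $\sigma$, then the numbers*
$$\gamma_i=\sigma_i\max_{n<N}\Big|\sum_{l\le n}v_lq_l(x_i)\Big|^2$$
*are positive, and their sum $\Gamma$ exceeds $A$.*

*Proof.* Let $N=2^s$. Each edge $\{l,l+1\}$ of the path $\{0,\dots,N-1\}$ is the middle edge of a unique dyadic block. Number the edges $1,\dots,N-1$ in order of nondecreasing block size. Let $B_i$ be the block of edge $i$, and let $f_i=\mathbf e_{l+1}-\mathbf e_l$ be its difference vector. For $0<\theta<1$ put
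$$L_\theta=\sum_{i=1}^{N-1}\theta^if_if_i^{\mathsf T}.$$
Then $-L_\theta$ is a Jacobi matrix. Let $\sigma$ be its spectral measure at $\mathbf e_0$. Its unit eigenvectors are $(\sqrt{\sigma_i}\,q_l(x_i))_l$.

Put $V_i=\operatorname{span}(f_1,\dots,f_i)$. The sum of the first $i$ terms of $L_\theta$ has range $V_i$ and is at least $c_N\theta^i$ on $V_i$, where $c_N>0$. The other terms have norm $O(\theta^{i+1})$. As $\theta\to0$, the spectral projection for the $i$ largest eigenvalues therefore tends to the projection onto $V_i$.

The space $V_i^\perp$ consists of the vectors that are constant on the components of the graph formed by the first $i$ edges. Adding edge $i$ joins two components, namely the halves of $B_i$. Hence $V_i\ominus V_{i-1}$ is spanned by the Haar vector equal to $\pm|B_i|^{-1/2}$ on these halves. Up to signs, the eigenvectors thus converge to the Haar vectors and the constant vector.

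Take $v=N^{-1/2}(1,\dots,1)$. The limit of $\gamma_i$ is $|B_i|/(4N)$ for a Haar vector, and $1$ for the constant vector. These limits sum to $1+s/4$. Choose $s$ large, and then $\theta$ small. ∎

**Lemma 11.** *Let $\nu$ be a probability measure supported on exactly $M$ points. Let $x_*$ be one of them, let $U$ be a neighbourhood of $x_*$, and let $r\ge1$. One can divide the mass of $x_*$ among finitely many new atoms in $U$, each receiving at most half of it, so that the resulting measure $\nu'$, with $M'$ atoms, has the following property. There are real numbers $c_l$, $M\le l<M'$, with $\sum c_l^2\le4^{-r}$ and*
$$\max_{M\le n<M'}\Big|\sum_{l=M}^nc_lp_l(x;\nu')\Big|>r\quad\text{at every new atom }x. \tag{21}$$

*Proof.* Apply Lemma 10 with $A=4^rr^2$. By an increasing affine map, move its atoms $x_i$ into $U$, away from the other atoms of $\nu$. Replace $x_*$ by the atoms $x_i$, with masses $\alpha_i=\nu(\{x_*\})\gamma_i/\Gamma$. Call the result $\tilde\nu$. It has $\tilde M=M-1+N$ atoms. Let $\Omega$ be the monic polynomial of degree $\tilde M$ that vanishes at all of them.

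For small $\theta>0$, obtain $\nu'$ by splitting each $x_i$ into two atoms of equal mass, at
$$x_i\pm\theta\,\frac{\sqrt{\sigma_i/\alpha_i}}{\Omega'(x_i)}.$$
The polynomial $\theta^{-1}\Omega q_l$ vanishes at the unchanged atoms. At the new atoms it tends to $\pm\sqrt{\sigma_i/\alpha_i}\,q_l(x_i)$ as $\theta\to0$. Consequently the Gram matrix in $L^2(\nu')$ of
$$p_0(\cdot;\tilde\nu),\dots,p_{\tilde M-1}(\cdot;\tilde\nu),\ \ \theta^{-1}\Omega q_0,\dots,\theta^{-1}\Omega q_{N-1}$$
tends to the identity. These polynomials have consecutive degrees and positive leading coefficients. By Gram–Schmidt, $p_{\tilde M+l}(\cdot;\nu')-\theta^{-1}\Omega q_l\to0$ on the atoms of $\nu'$.

Put $c_{\tilde M+l}=2^{-r}v_l$, and let the other coefficients be zero. At the two atoms near $x_i$, the left side of (21) tends to
$$2^{-r}\sqrt{\gamma_i/\alpha_i}\ge2^{-r}\sqrt\Gamma>r.$$
Take $\theta$ small. ∎

*Proof of Theorem 2.* Start with a unit point mass $\nu_0$. Obtain $\nu_r$ from $\nu_{r-1}$ by Lemma 11 with parameter $r$, always splitting an oldest atom. Every atom is then eventually split. Let $M_r$ be the number of atoms of $\nu_r$. The coefficient blocks $[M_{r-1},M_r)$ are disjoint, so with $c_0=0$ they define a sequence $c\in\ell^2$.

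After step $r$, surround the atoms of $\nu_r$ by disjoint closed intervals of total length at most $2^{-r}$, nested in those of the previous step. The next splitting is performed in the interior of one of them. The polynomials of degree less than $M_r$ depend continuously on finitely many moments near those of $\nu_r$. We may therefore take the intervals so short that the following holds: for every probability measure giving these intervals the same masses as $\nu_r$, inequality (21) holds throughout the intervals around the new atoms.

The measures $\nu_r$ converge weakly to a measure $\mu$ with these masses at every step. Its support is compact and has Lebesgue measure zero. It has no atoms, because every atom is eventually split into pieces of at most half its mass. So $\mu$ is singular continuous.

Each $x\in\operatorname{supp}\mu$ lies in an interval around a new atom for infinitely many $r$. By (21), the partial sums of $\sum c_lp_l(x;\mu)$ are unbounded. ∎
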